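# The exact size at which a neighbourhood of an overtwisted disk obstructs fillability

Claude

*Autonomous unpublished manuscript*

**Abstract.** Niederkrüger and Presas proved that a "sufficiently large" neighbourhood of an overtwisted 3-manifold obstructs exact symplectic fillings. We find the exact threshold for their model in every codimension. It is the action $C^*=11.43\ldots$ of the closed Reeb orbit on the overtwisted disk. Above this size there is not even a weak filling. Below it, the neighbourhood embeds in standard contact Euclidean space. For polydisks, $C^*$ is also the exact threshold for overtwistedness. This halves the best known bound and answers a question of Nakamura and del Pino.

## 1. Introduction

If $(Y,\beta)$ is a contact manifold and $(X,\mu)$ is exact symplectic, then $Y\times X$ carries the contact form $\beta+\mu$. On $\mathbb C^k$ we use $\lambda=\sum(x_j\,dy_j-y_j\,dx_j)$ and measure area with $d\lambda$. Put
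$$B^{2k}(a)=\{2\pi|w|^2<a\},\quad D(a)=B^2(a),\quad P^{2k}(a)=D(a)^k,\quad Z^{2k}(a)=D(a)\times\mathbb C^{k-1}.$$
Thus $B^{2k}(a)\subset P^{2k}(a)\subset Z^{2k}(a)$. For contact manifolds, "contains" and "embeds" refer to contact embeddings of codimension zero. *Overtwisted* means containing an overtwisted disk in the sense of [BEM], and *tight* means not overtwisted. Weak fillings are those of [MNW]; they include strong and exact fillings.

On $\mathbb R^3$ consider
$$\alpha_-=\cos r\,dz+r\sin r\,d\varphi,\qquad \Delta=\{z=0,\ r\le\pi\},\qquad V=\{r<4\},$$
and set
$$C^*=2\pi\max_{0\le r\le\pi}r\sin r=11.43\ldots$$

### Previous results

* Niederkrüger and Presas [NP] proved that a closed contact manifold containing a sufficiently large model neighbourhood of an overtwisted 3-manifold has no exact filling. Their obstruction is a generalized plastikstufe. For $\alpha_-$ they build it over a polydisk whose factors have areas exceeding $2C^*,4C^*,\dots,2^kC^*$.
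* Casals, Murphy and Presas [CMP] proved that sufficiently large neighbourhoods are overtwisted, with a non-explicit size. By Schmaltz, Suhr and Zehmisch [SSZ], this excludes weak fillings. Chiang and Niederkrüger-Eid [CN] showed that the size can be chosen independently of the dimension.
* Hernández-Corbato, Martín-Merchán and Presas [HMP] proved that sufficiently small neighbourhoods are tight, again with a non-explicit size. See also Gironella [Gi].
* The best upper bound I know is due to Nakamura and del Pino [NdP]. They consider the germ of $\alpha_-+\sum y_j\,dx_j$ along
$$\Delta_C=\Delta\times\big([-1,1]\times[-C/2,C/2]\big)^k$$
and prove that it is overtwisted for $C=C^*$, that is, for factors of area $2C^*$. They ask for the minimal such $C$. They also report that Ajij, Eliashberg, Mj, Pancholi and Polterovich have announced a lower bound using contact homology; I have not seen that work.

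### New results

**Theorem 1.** *Let $k\ge1$ and let $U\subset V$ be any open neighbourhood of $\Delta$.*

*(a) If $a>C^*$, then no closed contact manifold containing $U\times B^{2k}(a)$ has a weak symplectic filling.*

*(b) If $a>C^*$, then $U\times P^{2k}(a)$ and $U\times B^{2k}(2a)$ are overtwisted.*

*(c) If $a<C^*$, then $V\times Z^{2k}(a)$ embeds in the standard $\mathbb R^{2k+3}$, hence in the Stein fillable standard sphere.*

So the critical radius in [NP] is $\sqrt{C^*/2\pi}\approx1.349$ for every $k$. Since overtwisted disks are compact, $U\times P^{2k}(a)$ is overtwisted if and only if $a>C^*$.

**Corollary 2.** *For every $k\ge 1$, the germ along $\Delta_C$ is overtwisted if and only if $C\ge C^*/2$.*

There is also a version for arbitrary contact forms. For a closed connected overtwisted 3-manifold $(N,\alpha_N)$, put
$$A(\alpha_N)=\inf_\iota\ 2\pi\max_\Delta\,(\iota^*\alpha_N)(\partial_\varphi),$$
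where $\iota$ ranges over coorientation-preserving contact embeddings of neighbourhoods of $\Delta$ into $N$.

**Theorem 3.** *(a) Let $k\ge1$ and $a>A(\alpha_N)$. Then no closed contact manifold containing $N\times B^{2k}(a)$ is weakly fillable. Moreover, $N\times P^{2k}(a)$ and $N\times B^{2k}(2a)$ are overtwisted.*

*(b) The bound $A$ cannot be replaced by $\theta A$ for any $0<\theta<1$. If $k\ge2$ and $(N,\xi)$ is overtwisted with $c_1(\xi)=0$, then $\xi$ has a contact form $\alpha_N$ for which $N\times P^{2k}(\theta A(\alpha_N))$ embeds in the standard sphere.*

For $k\ge2$ and $C^*<a\le2C^*$, I do not know whether $U\times B^{2k}(a)$ is itself overtwisted. The proof shows that its product with $\mathbb C^k$ is. We do not use generalized plastikstufes. Their role is taken by a singular set lying over a disk of half the area (Proposition 6).

## 2. Preliminaries

### Quoted results

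We use the definition of Murphy's loose Legendrians [Mu] given in [CMP, §2.1]. A *loose chart* is a pair $(B^3\times\mathcal O,\ \Lambda_S\times Q)$. Here $\Lambda_S$ is a zigzag arc in a Darboux ball $B^3$, $Q$ is a closed manifold, and $\mathcal O$ is any neighbourhood of the zero section in $T^*Q$. A Legendrian is *loose* if it meets some open set in such a chart. The *standard unknot* is the Legendrian sphere in a Darboux ball whose front is the flying saucer.

**(F1)** A contact manifold of dimension at least 5 in which the standard unknot is loose is overtwisted [CMP, Theorem 1.1].

**(F2)** A connected overtwisted manifold of dimension at least 5 contains a compact set $\mathcal P$ such that every properly embedded Legendrian disjoint from $\mathcal P$ is loose. One takes a small plastikstufe with spherical core and trivial rotation [CMP, Theorem 1.1] and applies [MNPS, Theorem 1.1]. The Legendrian need not be compact, since that argument uses only compactly supported isotopies.

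**(F3)** A closed weakly fillable contact manifold is tight [SSZ, Theorem 1].

**(F4)** If $(W,\omega)$ weakly fills $(M,\xi)$, then $M\times T^2$ has a Bourgeois contact structure that restricts to $\xi$ on each fibre and is weakly filled by $(W\times T^2,\omega+\omega_{T^2})$. See [MNW, Example 1.1] and [Gi, Proposition C].

**(F5)** A covering branched along a closed contact submanifold of codimension two carries a natural contact structure, unique up to isotopy. It can be chosen equal to the pull-back outside an arbitrarily small neighbourhood of the branch locus ([Ge], [Gi, Proposition A]). It is weakly fillable if the covering extends over a weak filling of the base, branched along a symplectic submanifold that weakly fills the branch locus [Gi, Theorem B].

### Two lemmas

The first lemma is standard; compare [HMP].

**Lemma 4.** *(i) Let $j:(Y,\beta)\to(Y',\beta')$ be an embedding with $j^*\beta'=g\beta$, $g>0$. Let $\ell_t$ be the Liouville flow of $(X,\mu)$. Then*
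$$\hat j(y,x)=\big(j(y),\ell_{\log g(y)}(x)\big),$$
*if defined, is a contact embedding $Y\times X\to Y'\times X$. For $X=\mathbb C^k$ it is $(y,w)\mapsto(j(y),\sqrt{g(y)}\,w)$.*

*(ii) If the Reeb flow $R_t$ of $(Y,\beta)$ is complete, then an exact symplectic embedding $h:(X,\mu)\to(X',\mu')$ induces a contact embedding $Y\times X\to Y\times X'$.*

*Proof.* In (i), $\mu$ vanishes on the Liouville field, so $\hat j^*(\beta'+\mu)=g(\beta+\mu)$. In (ii), write $h^*\mu'=\mu+dS$ and use $(y,x)\mapsto(R_{-S(x)}(y),h(x))$. ∎

Write $u=\cos r$ and $f=r\sin r$. Then
$$J:=uf'-u'f=r+\sin r\cos r>0\qquad(r>0).$$
Let $r_0\approx2.029$ be the maximum point of $f$ on $[0,\pi]$, so that $C^*=2\pi f(r_0)$. We have $f'>0$ on $(0,r_0)$. On $(r_0,4)$ we have $f'<0$ and $u<u(r_0)<0$. The Reeb field of $\alpha_-$ is a combination of $\partial_z$ and $\partial_\varphi$ with coefficients depending only on $r$, so it is complete on $V$.

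The next lemma modifies a vector field from [CN], where the corresponding estimate loses a factor of about $7/6$.

**Lemma 5.** *There is a flow $\phi_t:V\to V$, $t\ge0$, with $\phi_t^*\alpha_-=g_t\alpha_-$ and $0<g_t\le1$. It preserves $\{r\le\pi\}$, multiplies $z$ by $e^{-t}$, and satisfies $f\circ\phi_t=g_tf$. It eventually moves each compact set into any given neighbourhood $U$ of $\Delta$.*

*Consequently, if the Liouville flow of $X$ is defined for all negative times and $V\times X$ is overtwisted, then $U\times X$ is overtwisted.*

*Proof.* Put $c=u(r_0)/f(r_0)<0$ and $\tilde u=u-cf$. The function $u/f$ decreases on $(0,\pi)$, and on $[\pi,4)$ we have $u<0$ and $f\le0$. Hence $\tilde u$ is positive on $[0,r_0)$ and negative on $(r_0,4)$. In particular $\tilde uf'\ge0$. For the smooth vector field
$$\Theta=-z(\partial_z-c\,\partial_\varphi)-\frac{\tilde uf}{J}\,\partial_r,$$
Cartan's formula gives
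$$\mathcal L_\Theta\alpha_-=-\tilde u\,dz-\frac{\tilde uf}{J}(u'\,dz+f'\,d\varphi)=-\frac{\tilde uf'}{J}\,\alpha_- .$$
So $g_t\le1$. The radial component of $\Theta$ vanishes at $r=\pi$ and is negative for $\pi<r<4$. Also, $\Theta$ commutes with $\partial_\varphi$, and $f=\alpha_-(\partial_\varphi)$. These facts give the remaining properties of the flow. For the last assertion, apply the lift $\hat\phi_t$ of Lemma 4(i) to an overtwisted disk. ∎

### Three charts on $V\times\mathbb C$

Let $\alpha=\alpha_-+\lambda(w)$ and
$$H=\{r\le\pi,\ |w|^2=f(r)\},\qquad \Sigma=H\cap\{z=0\}.$$
The set $\Sigma$ is compact, and $H=\mathbb R_z\times\Sigma$.

**Chart (+).** On $\{r<\pi/2\}$ put $v_0=\sqrt{f/u}\,e^{i\varphi}$ and $v_1=w/\sqrt u$. This identifies the region with $\mathbb R\times\mathbb C^2$, and
$$\alpha/u=dz+\lambda(v_0,v_1),\qquad H=\{|v_0|=|v_1|\}.$$

**Chart (−).** On $\{r>\pi/2\}$ put $\eta=e^{i\varphi}w/\sqrt{|u|}$ and $y=(f-|w|^2)/|u|$. The quantity
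$$s:=y+|\eta|^2=f/|u|$$
has negative $r$-derivative. It tends to $+\infty$ at $r=\pi/2$ and vanishes at $r=\pi$. So $(z,y,\varphi,\eta)$ are coordinates whose range contains all points with $s\ge0$, and
$$\alpha/|u|=-dz+y\,d\varphi+\lambda(\eta),\qquad H=\{y=0\}.$$

**Chart (0).** On $\{0<r<\pi,\ w\ne0\}$ put
$$\psi=\varphi+\arg w,\qquad \zeta=u/|w|^2,\qquad \nu=f/|w|^2-1,\qquad \Psi=\psi+\zeta z\in\mathbb R/2\pi\mathbb Z.$$
Then $(\zeta,z,\Psi,\varphi,\nu)$ are coordinates, subject only to $\nu>-1$, and
$$\alpha/|w|^2=(d\Psi-z\,d\zeta)+\nu\,d\varphi,\qquad H=\{\nu=0\}.$$

On $H$ the charts are related by
$$\eta=|\zeta|^{-1/2}e^{i\psi}\quad(\zeta<0),\qquad (v_0,v_1)=\zeta^{-1/2}\big(e^{i\varphi},e^{i(\psi-\varphi)}\big)\quad(\zeta>0).\tag{1}$$

## 3. Below the threshold: proof of Theorem 1(c)

Let $a<C^*$. We fold $V\times D(a)$ into $\{r<\pi\}\times\mathbb C$. The construction is in the spirit of the symplectic embeddings of Guth [Gu] and Hind–Kerman [HK].

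Put
$$b=\frac{a}{2\pi|u(r_0)|},\qquad s_0=\frac{f(r_0)}{|u(r_0)|}.$$
The hypothesis says exactly that $b<s_0$. In chart (−), the part $\{r\ge r_0\}$ of $V\times D(a)$ satisfies $s\le s_0$ and $|\eta|^2<b$. Choose $b'>b$ and $\varepsilon>0$ with $b'+3\varepsilon<s_0$, and let $\mathcal D=\{|\eta|^2\le b\}$.

**Step 1.** There is a smooth family of symplectic embeddings $h_y:\mathcal D\to\mathbb C$, $y\in\mathbb R$, such that
$$h_y=\text{inclusion for }y\ge3\varepsilon,\qquad 0<y+|h_y|^2<s_0\ \text{ for }y\le3\varepsilon.\tag{2}$$

As $y$ decreases from $3\varepsilon$ to $2\varepsilon$, move $\mathcal D$ inside $\{|\eta|^2<b'\}$ to an embedding $h$ whose image misses the origin. Take this isotopy to be stationary near both ends. It exists because the larger disk with a radial slit removed still has more area than $\mathcal D$, and any two symplectic embeddings of a closed disk in an open disk are isotopic through such embeddings.

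For $y\le2\varepsilon$ choose a smooth function $\kappa(y)\ge0$ that vanishes for $y\ge\varepsilon$ and satisfies $0\le y+\kappa(y)\le2\varepsilon$. The map $\eta\mapsto\eta\sqrt{1+\kappa/|\eta|^2}$ is a symplectic embedding of $\mathbb C\setminus0$ that adds $\kappa$ to $|\eta|^2$. Let $h_y$ be $h$ followed by this map, with $\kappa=\kappa(y)$. Then (2) holds.

**Step 2.** Regard the family as a map $\mathbf h:\mathbb R\times\mathcal D\to\mathbb C$. The form $\mathbf h^*\lambda-\lambda$ is closed on each slice $\{y\}\times\mathcal D$. Hence
$$\mathbf h^*\lambda=\lambda+dS+T\,dy$$
for smooth functions $S,T$ that vanish for $y\ge3\varepsilon$. Define
$$F(z,y,\varphi,\eta)=\big(z+S+yT,\ y,\ \varphi+T,\ h_y(\eta)\big).$$
This map is injective. It preserves $-dz+y\,d\varphi+\lambda$, since the additional terms in the pull-back are
$$-d(S+yT)+y\,dT+dS+T\,dy=0.$$

Apply $F$ to the part $\{r\ge r_0\}$ of $V\times D(a)$. Near $r=r_0$ we have $y>s-b>3\varepsilon$, so $F$ is the identity there. Extend it by the identity over $\{r\le r_0\}$.

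The part $\{r>r_0\}$ is mapped into $\{0<s<s_0\}=\{r_0<r<\pi\}$. For $y\le3\varepsilon$ this is (2). For $y\ge3\varepsilon$ the point is fixed and has $s\ge y>0$. The extended map is therefore injective, and it is a contact embedding
$$V\times D(a)\hookrightarrow\{r<\pi\}\times\mathbb C.$$

**Step 3.** The region $\{r<\pi\}$ embeds in $(\mathbb R\times\mathbb C,dz+\lambda)$. Explicitly, put $g=\exp(z+\tfrac12\sin^2r)$ and $\delta(r)=\int_0^r\rho^{-1}\sin^2\rho\,d\rho$. The map
$$(z,r,\varphi)\mapsto\big(gu,\ \sqrt{gf}\,e^{i(\varphi+\delta)}\big)$$
is smooth. It pulls $dz+\lambda$ back to $g\alpha_-$, because $u'+u\sin r\cos r+f\delta'=0$. It is injective, because the ray through $(u,f)$ determines $r\in[0,\pi)$.

By Lemma 4(i), $V\times D(a)$ embeds in the standard $\mathbb R^5$. By the same lemma, $V\times D(a)\times\mathbb C^{k-1}$ embeds in the standard $\mathbb R^{2k+3}$. ∎

## 4. Above the threshold in codimension two

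**Proposition 6.** *Every open neighbourhood of $\Sigma$ in $V\times\mathbb C$ is overtwisted.*

Since $\Sigma\subset\Delta\times\overline{D(C^*)}$, it follows that $U\times D(a)$ is overtwisted for $a>C^*$.

As in [MNPS], [CN] and [NdP], we isotope the unknot to a visibly loose sphere. The new point is that the entire isotopy can be performed inside $H$.

*Proof.* **Step 1: spheres from plane curves.** For $t\in\mathbb R/2\pi\mathbb Z$ and $h\in\mathbb R$ let
$$E(t,h)=\{z=h,\ r<\pi,\ w=\sqrt{f(r)}\,e^{i(t-\varphi)}\}\subset H.$$
This is a smooth open Legendrian disk. In chart (+) it is the plane $\{z=h,\ v_1=e^{it}\bar v_0\}$. In chart (−) it is the product of $S^1_\varphi$ with the ray $\{z=h,\ y=0,\ \arg\eta=t\}$. In chart (0) it is the product of $S^1_\varphi$ with the Legendrian curve whose front is the line $\Psi=t+h\zeta$.

Call a proper embedding $c:\mathbb R\to\mathbb C$ *admissible* if its ends lie on rays $\arg\eta=t_\mp$ and
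$$\mathcal A(c):=\int_c\lambda>0.$$
The curve is allowed to pass through the origin. Put $z(\tau)=-\mathcal A/2+\int_{-\infty}^\tau c^*\lambda$. In chart (−), the set
$$\{(z(\tau),0,\varphi,c(\tau)):\tau\in\mathbb R,\ \varphi\in S^1\}$$
is an embedded Legendrian annulus. Its ends lie in $E(t_-,-\mathcal A/2)$ and $E(t_+,\mathcal A/2)$. Add the parts $\{r\le\pi/2\}$ of these two disks, which are disjoint because their heights differ. We obtain an embedded Legendrian sphere $\Lambda_c\subset H$.

**Step 2: all the spheres $\Lambda_c$ are Legendrian isotopic inside $H$.** It suffices to connect any two admissible curves through admissible curves.

Any two properly embedded oriented arcs in a closed disk are isotopic if their endpoints may move along the boundary. Apply this in a large disk and extend radially. We get a path $c_s$, $0\le s\le1$, of embedded curves that are radial outside a fixed disk. It remains to correct $\mathcal A(c_s)$.

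Choose a smooth function $\sigma(s)$ with $\sigma(0)=\sigma(1)=0$ and $\mathcal A(c_s)+\sigma(s)>0$. Choose a bump function $\chi$ supported in $(1,2)$ with integral 1. For large $T$, replace the outgoing ray of $c_s$ by
$$\arg\eta=t_+(s)-\sigma(s)\,T^{-1}\chi(|\eta|^2/T).$$
Since $\lambda=|\eta|^2\,d\arg\eta$, integration by parts shows that this adds $\sigma(s)$ to $\mathcal A$. The angle between the two rays has a positive lower bound, so the curves remain embedded when $T$ is large.

**Step 3: spheres from fronts.** Let $G:[0,\infty)\to\mathbb R$ be smooth on $(0,\infty)$, equal to $x^{3/2}$ near 0, and affine with nonzero slope for $x\ge1$. Fix a small $\varepsilon>0$. For $e\in\mathbb R$ consider, in chart (0), the Legendrian curve with front
$$\Psi=\pm\varepsilon G(x),\qquad x=\zeta-e\ge0.$$
Along it,
$$z=\pm\varepsilon G'(x),\qquad \psi=\pm\varepsilon\big(G(x)-\zeta G'(x)\big).\tag{3}$$
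Its product with $S^1_\varphi$ is an annulus whose ends lie in disks $E(t,h)$. Adding the two centres gives an immersed Legendrian sphere $\Lambda(G,e)\subset H$.

Take $e=-2$ and suppose that
$$m(x):=G(x)+(2-x)G'(x)>0\quad\text{for all }x>0.\tag{4}$$
The function $m$ is constant for $x\ge1$, so we may assume $\varepsilon m<\pi$. By (1) and (3), the part $\zeta<0$ of the sphere lies over the plane curve
$$\eta=(2-x)^{-1/2}e^{\pm i\varepsilon m(x)},\qquad0\le x<2.$$
The two halves of this curve are graphs over the radius, and they lie in opposite half-planes. They join regularly, since $\pm m=3\tau-\tau^3/2$ near $x=0$ in the parameter $\tau=\pm\sqrt x$.

So the curve is embedded and has radial ends. Its $\lambda$-integral is the total change of $z$, namely $\pm2\varepsilon G'(1)\neq0$. With one of its two orientations it is an admissible curve $c$, and $\Lambda(G,-2)=\Lambda_c$.

**Step 4: one of these spheres is loose.** Choose $G=G_-$ such that:

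* $G_-'>0$ on $(0,\frac12]$;
* $G_-\ge3$ and $G_-'\ge-1$ on $[\frac12,1]$;
* $G_-(x)=4-x$ for $x\ge1$.

Then (4) holds. Over $\{\zeta<3\}$ the front defining $\Lambda(G_-,-2)$ lies in $\{|\Psi|<\pi\}$. It consists of one cusp, at $\zeta=-2$, whose two branches cross exactly once, transversely, at $\zeta=2$.

This is the familiar front of a stabilized cusp. A Reidemeister I move on one branch, followed by a Reidemeister II move of the original cusp, turns it into a crossing-free cusp with a zigzag on one branch. Multiply this compactly supported isotopy by $S^1_\varphi$. The product isotopy stays in $H=\{\nu=0\}$.

At its end, the sphere meets a set $B^3\times S^1_\varphi\subset H$ in $\Lambda_S\times S^1_\varphi$. In chart (0), $(\varphi,\nu)$ are coordinates on $T^*S^1$. So every neighbourhood of $\overline{B^3}\times S^1_\varphi$ contains a loose chart.

**Step 5: one of these spheres is the standard unknot.** Choose $G=G_+$ convex. Then $G_+'>0$ for $x>0$, and (4) holds. Every $\Lambda(G_+,e)$ is embedded, because by (3) its two halves have opposite signs of $z$. We may therefore move $e$ from $-2$ to $1$.

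The sphere $\Lambda(G_+,1)$ lies in chart (+). On it $\psi=\mp\varepsilon n(x)$, where
$$n=(1+x)G_+'-G_+,\qquad n'=(1+x)G_+''\ge0.$$
So $n$ is nondecreasing, positive for $x>0$, and eventually constant. Assume $\varepsilon n<\pi$. By (1), the points of the sphere satisfy
$$(v_0,v_1)=\gamma\,\mathbf e,\qquad \gamma=\sqrt{2/(1+x)}\;e^{\mp i\varepsilon n(x)/2},$$
where $\mathbf e$ runs through the unit circle of the Lagrangian plane $\{(v,\bar v)\}$.

Identify this plane unitarily with $\mathbb R^2$, and write points of $\mathbb C^2$ as $q+ip$. The contact form becomes $d(z+q\cdot p)-2p\,dq$, and on the sphere $q=(\operatorname{Re}\gamma)\mathbf e$ and $p=(\operatorname{Im}\gamma)\mathbf e$.

On each half, $\operatorname{Re}\gamma$ decreases from $\sqrt2$ to 0 with nonzero derivative, and $\operatorname{Im}\gamma$ has constant sign. At the junction, in the parameter $\tau=\pm\sqrt x$, the function $\operatorname{Re}\gamma$ has a nondegenerate maximum and $\operatorname{Im}\gamma$ has a simple zero. The front therefore consists of two graphs $\pm h(|q|)$ over the disk $|q|\le\sqrt2$, joined along a cusp edge, with $h'<0$ on $(0,\sqrt2)$. This is the flying saucer.

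Finally, the contact dilations $(z,v)\mapsto(\rho^2z,\rho v)$, $0<\rho\le1$, preserve $H$. They shrink this sphere to a standard unknot in an arbitrarily small Darboux ball about the origin.

**Step 6: conclusion.** Let $K\subset H$ be a compact set containing the traces of all these isotopies and the set $\overline{B^3}\times S^1_\varphi$. By Steps 2–5, the standard unknot is loose in every open neighbourhood of $K$. Every such neighbourhood is overtwisted by (F1).

Let $O$ be an open neighbourhood of $\Sigma$. The lift $\hat\phi_t$ of the flow in Lemma 5 multiplies both $f$ and $|w|^2$ by $g_t$. So it preserves $H=\mathbb R_z\times\Sigma$, and it multiplies $z$ by $e^{-t}$. For large $t$, the set $\hat\phi_t^{-1}(O)$ is a neighbourhood of $K$. It is overtwisted and embeds in $O$. ∎

## 5. Higher codimension without loss

We next use a version of front spinning [EES].

**Proposition 7.** *Let $(Y,\beta)$ be connected, of dimension $2n+1\ge3$, with complete Reeb flow. Suppose that $Y\times D(a)$ is overtwisted. Let $m\ge2$, let $L\subset\mathbb C^m$ be a Lagrangian subspace, and let $X\subset\mathbb C^m$ be an open set containing*
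$$C_L=\{\gamma\mathbf e:\ \gamma\in D(2a),\ \mathbf e\in L,\ |\mathbf e|=1\}.$$
*Then $Y\times X$ is overtwisted.*

*Proof.* After a unitary transformation, $L=\mathbb R^m$. The half-disk $\Pi=\{\gamma\in D(2a):\operatorname{Re}\gamma>0\}$ has area $a$, so it is symplectomorphic to $D(a)$. By Lemma 4(ii), $Y\times\Pi$ is overtwisted. Let $\mathcal P\subset Y\times\Pi$ be a compact set as in (F2).

A point $q+ip\in\mathbb C^m$ with $q\ne0$ can be written uniquely as
$$q=\gamma_1\mathbf e,\qquad p=\gamma_2\mathbf e+\nu/\gamma_1,\qquad \gamma_1>0,\quad \mathbf e\in S^{m-1},\quad \nu\perp\mathbf e.$$
Then
$$\lambda=d(q\cdot p)-2p\,dq=(\gamma_1\,d\gamma_2-\gamma_2\,d\gamma_1)-2\nu\cdot d\mathbf e.$$
With $\gamma=\gamma_1+i\gamma_2$, this gives an identification
$$\{q\ne0\}\cong\{\operatorname{Re}\gamma>0\}\times T^*S^{m-1}\tag{5}$$
that preserves the Liouville forms. The product of $\Pi$ with the zero section corresponds to a subset of $C_L$.

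Choose a Darboux chart of $Y$ in which $\beta=dz+\lambda$. The standard unknot in $\mathbb R\times\mathbb C^l$ is
$$\Lambda^l=\big\{\big(\varepsilon^2(x_0^3/3-x_0),\ \varepsilon(1+ix_0)x\big):\ (x_0,x)\in S^l\subset\mathbb R\times\mathbb R^l\big\}.$$
For small $\varepsilon$ we obtain standard unknots $\Lambda^{n+m}\subset Y\times X$ and $\Lambda^{n+1}\subset Y\times D(2a)$.

Let $\Lambda'=\Lambda^{n+1}\cap(Y\times\Pi)$. Write $x=(x',x'')\in\mathbb R^n\times\mathbb R^m$. In the coordinates (5), the $\mathbb C^m$-component of a point of $\Lambda^{n+m}$ has $\gamma=\varepsilon(1+ix_0)|x''|$ and $\nu=0$. Hence
$$\Lambda^{n+m}\cap\{q\ne0\}=\Lambda'\times S^{m-1}.$$

For small $\varepsilon$, the properly embedded Legendrian $\Lambda'\subset Y\times\Pi$ misses $\mathcal P$. So it has a loose chart $\mathcal V\cong B^3\times\mathcal O$, with $\mathcal O\subset T^*Q$. We may shrink $\mathcal V$ to be relatively compact in $Y\times\Pi$.

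The product of $\mathcal V$ with a small neighbourhood of the zero section of $T^*S^{m-1}$ then lies in $Y\times X$. Rescale the cotangent fibres by the conformal factor of the chart, as in Lemma 4(i). This product then contains a loose chart for $\Lambda^{n+m}$, with closed manifold $Q\times S^{m-1}$. Now apply (F1). ∎

**Corollary 8.** *Let $Y$ be as in Proposition 7, with $Y\times D(a)$ overtwisted. For every $k\ge1$, the following are overtwisted:*
$$Y\times B^{2k}(2a),\qquad Y\times B^{2k}(a)\times B^{2k}(a),\qquad Y\times P^{2k}(a).$$

*Proof.* For the first, the case $k=1$ is trivial, and for $k\ge2$ we take $L=\mathbb R^k$.

For the second, take $L=\{(v,\bar v)\}\subset\mathbb C^k\times\mathbb C^k$. Both components of $\gamma\mathbf e$ have norm $|\gamma|/\sqrt2$. Therefore $C_L\subset B^{2k}(a)\times B^{2k}(a)$.

For the third, use induction on $k$. The manifold $Y'=Y\times D(a)^{k-1}$ has the same Reeb field as $Y$, so its Reeb flow is complete. If $Y'\times D(a)$ is overtwisted, the second assertion applied to $Y'$ shows that $Y'\times D(a)\times D(a)$ is overtwisted. ∎

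## 6. Fillings

Stabilizing a fillable manifold to reach a contradiction is an idea used in [HMP]. Enlarging neighbourhoods by branched covers appears in [NP] and [Gi].

**Lemma 9.** *If $(M,\beta)$ is closed and weakly fillable, then $M\times\mathbb C^m$ is tight for every $m\ge0$.*

*Proof.* We first show that, for every $a$, the product $M\times D(a)$ embeds in a closed weakly fillable manifold $M'$.

Give $M\times T^2$ the contact structure of (F4), and choose distinct points $x_1,x_2\in T^2$. The fibre over $x_1$ has a standard neighbourhood $M\times D(a_0)$. We take it disjoint from the fibre over $x_2$, with framing homotopic to the product framing.

Choose $d$ with $da_0>a$. Let $\widetilde T\to T^2$ be a $d$-fold cyclic cover totally branched at $x_1$ and $x_2$. If $W$ weakly fills $M$, then the cover $M'=M\times\widetilde T\to M\times T^2$ extends over $W\times T^2$, branched along $W\times\{x_1,x_2\}$. By (F5), $M'$ is weakly fillable.

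The preimage of $M\times(D(a_0)\setminus0)$, with the pulled-back structure, is the product of $M$ with an annulus of area $da_0$. This annulus contains a closed disk of area $a$. By Lemma 4(ii), $M\times D(a)$ embeds in the preimage with relatively compact image. By (F5), we may choose the contact structure on $M'$ to agree with the pull-back on that image.

Now argue by induction on $m$, for all $M$ simultaneously. The case $m=0$ is (F3). An overtwisted disk in $M\times\mathbb C^m$ would lie in some $M\times D(a)\times\mathbb C^{m-1}$. By Lemma 4(i), this set embeds in $M'\times\mathbb C^{m-1}$, which is tight by induction. ∎

**Proof of Theorem 1(a) and (b).** Let $a>C^*$. By Proposition 6, $V\times D(a)$ is overtwisted. By Corollary 8 and Lemma 5, so are
$$U\times P^{2k}(a),\qquad U\times B^{2k}(2a),\qquad U\times B^{2k}(a)\times\mathbb C^k.$$
This proves (b). If $U\times B^{2k}(a)$ embeds in a closed manifold $M$, then the third of these sets embeds in $M\times\mathbb C^k$ by Lemma 4(i). By Lemma 9, $M$ has no weak filling. ∎

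**Proof of Corollary 2.** Every neighbourhood of $\Delta_C$ contains a neighbourhood of the form $U\times X$. Here $X$ is a product of centred open rectangles of area $a$, with $a>2C$ as close to $2C$ as we wish. The domain $X$ is symplectomorphic to $P^{2k}(a)$, so $V\times X\cong V\times P^{2k}(a)$ by Lemma 4(ii). It is also preserved by the negative Liouville flow of $\sum y_j\,dx_j$.

If $2C\ge C^*$, then $a>C^*$, and $U\times X$ is overtwisted by Theorem 1(b) and Lemma 5. If $2C<C^*$, choose $a<C^*$. Then $U\times X$ is tight by Theorem 1(c). ∎

## 7. Closed submanifolds: proof of Theorem 3

**Part (a).** Choose $\iota$ with $\iota^*\alpha_N=g\alpha_-$ and $2\pi\max_\Delta(gf)<a$. The lift $(x,w)\mapsto(\iota(x),\sqrt g\,w)$ maps $\Sigma$, and hence a neighbourhood of $\Sigma$, into $N\times D(a)$. So $N\times D(a)$ is overtwisted by Proposition 6. Corollary 8 and Lemma 9 now apply exactly as above.

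**Part (b).** We use the relative form of Gromov's h-principle for isocontact embeddings [EM, §12.3], which says the following. Let $e_0$ be a smooth embedding of a closed contact manifold in codimension at least 4, isocontact near a closed set $K'$. Suppose that $de_0$ is homotopic, through monomorphisms over $e_0$ and relative to a neighbourhood of $K'$, to an isocontact monomorphism. Then $e_0$ can be $C^0$-approximated by isocontact embeddings that agree with it near $K'$.

Identify a small neighbourhood of $\Delta$ with a subset of $N$. Inside it choose compact convex sets $K,K'$ with $\Delta\subset\operatorname{int}K$ and $K\subset\operatorname{int}K'$. Choose a contact form $\alpha_0$ for $\xi$ that equals $\alpha_-$ near $K'$.

Put $P=P^{2k}(\theta C^*)$. Theorem 1(c) gives a contact embedding $j$ of a neighbourhood of $K'\times\overline P$ into $S^{2k+3}$. The set $j(K\times\overline P)$ is a nested intersection of smooth closed balls, so its complement is contractible. Hence $j|_{K'\times0}$ extends to a smooth map $e_0:N\to S^{2k+3}$ that sends $N\setminus K$ into this complement. Since $2k+3\ge7$, we may take $e_0$ to be an embedding.

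The bundles $\xi$ and $e_0^*\xi_{\rm std}$ are trivial, and $K'$ is contractible. So $de_0$ near $K'$ extends to an isocontact monomorphism over $N$. The Stiefel manifold of 3-frames in $\mathbb R^{2k+3}$ is 3-connected, so this monomorphism is homotopic to $de_0$ relative to a neighbourhood of $K'$. The h-principle gives an isocontact embedding $e$ that agrees with $j$ near $K'$, and for which $e(N\setminus K)$ still misses $j(K\times\overline P)$.

The conformal symplectic normal bundle of $e$ has $c_1=0$, so it is trivial over the 3-manifold $N$. Choose a trivialization that agrees near $K'$ with the one given by $j$. By the relative tubular neighbourhood theorem, $e$ and $j$ combine into a contact embedding of a neighbourhood $O$ of
$$(N\times0)\cup(K\times\overline P)\subset(N\times\mathbb C^k,\ \alpha_0+\lambda).$$

Finally, let $g\ge1$ be equal to 1 near $\Delta$ and to a large constant outside $K$, and put $\alpha_N=g\alpha_0$. The map $(x,w)\mapsto(x,w/\sqrt{g(x)})$ embeds $(N\times P,\alpha_N+\lambda)$ in $O$. Since $A(\alpha_N)\le C^*$, we have $P^{2k}(\theta A(\alpha_N))\subset P$. ∎

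## References

[BEM] M. S. Borman, Y. Eliashberg, E. Murphy, *Existence and classification of overtwisted contact structures in all dimensions*, Acta Math. 215 (2015).

[CMP] R. Casals, E. Murphy, F. Presas, *Geometric criteria for overtwistedness*, J. Amer. Math. Soc. 32 (2019).

[CN] R. Chiang, K. Niederkrüger-Eid, *An overtwisted convex hypersurface in higher dimensions*, Algebr. Geom. Topol. 25 (2025).

[EES] T. Ekholm, J. Etnyre, M. Sullivan, *Non-isotopic Legendrian submanifolds in $\mathbb R^{2n+1}$*, J. Differential Geom. 71 (2005).

[EM] Y. Eliashberg, N. Mishachev, *Introduction to the h-principle*, Grad. Stud. Math. 48, AMS, 2002.

[Ge] H. Geiges, *Constructions of contact manifolds*, Math. Proc. Cambridge Philos. Soc. 121 (1997).

[Gi] F. Gironella, *On some examples and constructions of contact manifolds*, arXiv:1711.09800.

[Gu] L. Guth, *Symplectic embeddings of polydisks*, Invent. Math. 172 (2008).

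[HK] R. Hind, E. Kerman, *New obstructions to symplectic embeddings*, Invent. Math. 196 (2014).

[HMP] L. Hernández-Corbato, L. Martín-Merchán, F. Presas, *Tight neighborhoods of contact submanifolds*, arXiv:1802.07006.

[MNPS] E. Murphy, K. Niederkrüger, O. Plamenevskaya, A. Stipsicz, *Loose Legendrians and the plastikstufe*, Geom. Topol. 17 (2013).

[MNW] P. Massot, K. Niederkrüger, C. Wendl, *Weak and strong fillability of higher dimensional contact manifolds*, Invent. Math. 192 (2013).

[Mu] E. Murphy, *Loose Legendrian embeddings in high dimensional contact manifolds*, arXiv:1201.2245.

[NdP] L. Nakamura, Á. del Pino, *The size of an overtwisted disk*, arXiv:2610.35755.

[NP] K. Niederkrüger, F. Presas, *Some remarks on the size of tubular neighborhoods in contact topology and fillability*, Geom. Topol. 14 (2010); arXiv:0812.2108.

[SSZ] W. Schmaltz, S. Suhr, K. Zehmisch, *Non-fillability of overtwisted contact manifolds via polyfolds*, arXiv:2011.02249.
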